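\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{The spectral gap threshold of mixed spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamics of mixed spherical spin glasses without external
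field. For every finite mixture of degree at least three we determine an explicit
temperature above which the spectral gap is of order one and below which it is
exponentially small. The proofs use a transport of the Gibbs measure along
solutions of the TAP equation and a second moment estimate that is valid for all
mixtures.
\end{abstract}

\section{Introduction}

A standard model for relaxation in a rugged energy landscape is the Langevin
diffusion on the unit sphere $\Sp\subseteq\R^N$ with invariant probability measure
\begin{equation}\label{e:mu}
 \mu(\mathrm{d}x)\propto e^{Nh(x)}\dd x\,,\qquad
 \E\,h(x)h(x')=\frac{\beta^2}{N}\,\xi(\la x,x'\ra)\,.
\end{equation}
Here $h$ is a centered Gaussian polynomial, $\beta>0$ is the inverse temperature,
and the polynomial $\xi$ is called the mixture. The model is pure if $\xi(q)=q^p$.
Relaxation from the worst initial state is governed by the spectral gap
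\begin{equation}\label{e:gap}
 \gap_N:=\inf_f\frac{N^{-1}\int|\nabla f|^2\dd\mu}{\Var_\mu f}\,,
\end{equation}
where $f$ runs through the nonconstant Lipschitz functions on $\Sp$. The factor
$N^{-1}$ corresponds to the usual normalization on the sphere of radius $\sqrt N$.

Gheissari \& Jagannath \cite{GJ} showed that the gap is of order one at very high
temperature and, for pure models, exponentially small at very low temperature.
Further criteria for an exponentially small gap are due to Ben Arous \& Jagannath
\cite{BJ18}; see also Badiei Khuzani \cite{BK} for mixed models. For pure models
Barrat, Burioni \& M\'ezard \cite{BBM} identified a temperature $T_{BBM}$ at which
metastable states appear around the ground states. Ben Arous \& Jagannath
\cite{BJ24} proved that the gap is exponentially small below $T_{BBM}$ if $p\ge4$,
and they asked whether it is of order one above $T_{BBM}$.

The definition of $T_{BBM}$ uses homogeneity. In a pure model the critical points
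of $h$ on different spheres lie on common rays, and their stability is determined
by their energy. Both properties are lost for mixtures. The corresponding transition
for a general mixture is called the uniqueness threshold by Huang, Mohanty,
Rajaraman \& Wu \cite{HMRW}. They proved weak Poincar\'e inequalities under the
condition
\begin{equation}\label{e:SL}
 \beta^2(1-q)^2\xi''(q)<1\qquad\text{for all }q\in[0,1]
\end{equation}
of Huang, Montanari \& Pham \cite{HMP}. Such inequalities disregard sets of very
small measure and do not bound \eqref{e:gap}.

Our aim is to locate the transition for all mixtures and to show that there is only
one. For $d>1$ let $w_*(d)$ be the unique solution $w\in(0,1)$ of
\[
 1+w+\log\frac dw=\frac{d}{d+1}\,\frac{(1+w)^2}{w}
\]
and set
\begin{equation}\label{e:betastar}
 \beta_*^2:=\inf_{0<q<1}\frac{w_*\big(q\xi''(q)/\xi'(q)\big)}{(1-q)^2\,\xi''(q)}\,.
\end{equation}
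We prove that $\gap_N$ stays bounded away from zero if $\beta<\beta_*$ and is
exponentially small if $\beta>\beta_*$. No assumption on parity or on the type of
replica symmetry breaking is needed. For pure models $\beta_*=1/T_{BBM}$, so the
question from \cite{BJ24} is covered as a special case.

Both parts rest on the free energy of Thouless, Anderson \& Palmer \cite{TAP} (short
TAP). At high temperature we transport $\mu$ along its critical points in an
external field that decreases from infinity to zero. This is the heat flow transport
of Kim \& Milman \cite{KM}, written in the variables of Eldan's stochastic
localization \cite{El}, with the mean of the tilted measure replaced by a TAP
solution as in the sampling algorithms of \cite{AMS,HMP}. The transport breaks down
where the TAP Hessian degenerates, and we do not exclude that. Instead we show that
the transported density is strongly log-convex in some direction before a breakdown
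occurs, so that these regions carry no small eigenvalue. The pieces are put together
by the localization formula of semiclassical analysis (cf.~Simon \cite{Si}).

At low temperature we find a spherical cap with a bottleneck, following the approach
of Franz \& Parisi \cite{FP}, Subag \cite{Su17b}, and \cite{BJ24}. The difficulty is to
show that a suitable center exists. Expected numbers of critical points were computed
by Auffinger, Ben Arous \& \v Cern\'y \cite{ABC} and Auffinger \& Ben Arous \cite{AB}.
They were shown to be typical for pure models by Subag \cite{Su17a} and for nearly
pure ones by Ben Arous, Subag \& Zeitouni \cite{BSZ}. We prescribe only the Lagrange
multiplier and leave the energy free. Then the second moment method works for every
mixture, because the pure models with real exponent turn out to be the extremal case.

Section~\ref{s:form} introduces the relevant quantities and Section~\ref{s:results}
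contains the statements. Random matrix bounds, some calculus, and the inequality
behind the second moment estimate are collected in Section~\ref{s:prep}. The theorems
are proved in Section~\ref{s:proofs}.

\medskip
\noindent\textbf{Notation and Conventions:}
For matrices and tensors $\|\cdot\|$ is the operator norm and $\|\cdot\|_{HS}$ the
Hilbert--Schmidt norm. The volume of the unit ball in $\R^N$ is $\omega_N$. Constants
$c,C>0$ may change from line to line and never depend on $N$, and $o(1)$ refers to
$N\to\infty$. A GOE matrix has off-diagonal variance $1/N$ and diagonal variance
$2/N$. All almost sure statements come from the Borel--Cantelli lemma, so they hold
for any joint realization of the models with different $N$.

\section{Formulation of the problem}\label{s:form}

Throughout, $\xi(q)=\sum_{p=2}^P\xi_pq^p$ with $\xi_p\ge0$, $\xi_P>0$, and $P\ge3$.
With independent standard Gaussian variables $g_{i_1\dots i_p}$ we set
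\[
 h(x):=\frac{\beta}{\sqrt N}\sum_{p=2}^P\sqrt{\xi_p}\sum_{i_1,\dots,i_p=1}^N
 g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p}\qquad(x\in\R^N)\,.
\]
Except in Theorem~\ref{t:main} and Remark~\ref{r:main} we replace $\xi$ by
$\beta^2\xi$ and thus take $\beta=1$. We use
\[
 W(q):=(1-q)^2\xi''(q)\,,\qquad d(q):=\frac{q\,\xi''(q)}{\xi'(q)}\,,
\]
where $1<d(q)\le P-1$ for $q>0$. For $d>1$ and $0<w\le1$ let
\begin{equation}\label{e:Sigma}
 K(d,w):=\frac{d}{d+1}\,\frac{(1+w)^2}{w}\,,\qquad
 \Sigma(d,w):=\frac12\Big(1+w+\log\frac dw-K(d,w)\Big)\,.
\end{equation}
One computes
\begin{equation}\label{e:Sigma2}
 \partial_w\Sigma=\frac{(1-w)(d-w)}{2(d+1)w^2}\,,\qquad
 \Sigma(d,1)=\frac{\log d}2-\frac{d-1}{d+1}>0\,,
\end{equation}
and $2\Sigma(d,1/d)=2\log d+1/d-d<0$. Hence $\Sigma(d,\cdot)$ is increasing and has
exactly one zero $w_*(d)$. It lies in $(1/d,1)$ and depends continuously on $d$. In
particular $0<\beta_*<\infty$.

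For $m\in\R^N$ with $q=|m|^2<1$ the TAP free energy is
\[
 F(m):=h(m)+\tfrac12\log(1-q)+\tfrac12\big(\xi(1)-\xi(q)-(1-q)\xi'(q)\big)\,.
\]
With $z(q):=(1-q)^{-1}+(1-q)\xi''(q)$ we have
\begin{equation}\label{e:yD}
\begin{split}
 y(m)&:=-\nabla F(m)=z(q)\,m-\nabla h(m)\,,\\
 D(m)&:=-\nabla^2F(m)=z(q)I-\nabla^2h(m)+2z'(q)\,mm^T .
\end{split}
\end{equation}
Thus $m$ is a critical point of $F+\la y(m),\cdot\ra$. The smallest eigenvalue of
$D(m)$ is denoted by $\Lambda(m)$.

Let $\mathsf{s}_q$ be the centered semicircle law of variance $\xi''(q)$, whose upper
edge is $2\sqrt{\xi''(q)}$. For $0<q<1$ and $0<w<1$ we parametrize the points beyond
the edge by
\[
 \zeta(q,w):=\sqrt{\xi''(q)}\;\frac{1+w}{\sqrt w}\,.
\]
The classical formulas for the semicircle law read
\begin{equation}\label{e:sc}
 \int\frac{\mathsf{s}_q(\mathrm{d}u)}{\zeta-u}=\sqrt{\frac{w}{\xi''(q)}}\,,\qquad
 \int\log(\zeta-u)\,\mathsf{s}_q(\mathrm{d}u)=J(q,w):=\frac12\log\frac{\xi''(q)}w+\frac w2\,.
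\end{equation}
If $W(q)<1$, then $z(q)=\zeta(q,W(q))$, and the first integral at this point equals
$1-q$. If $W<1$ on $[0,1]$, this extends to $q=0$ and
\begin{equation}\label{e:edge}
 \inf_{0\le q<1}\Big(z(q)-2\sqrt{\xi''(q)}\Big)
 =\inf_{0\le q<1}\frac{(1-\sqrt{W(q)})^2}{1-q}>0\,.
\end{equation}

\section{Main results}\label{s:results}

\begin{theo}[Sharp threshold]\label{t:main}
Let $\beta_*$ be given by \eqref{e:betastar}. For each $\beta\ne\beta_*$ there is
$c=c(\xi,\beta)>0$ such that, almost surely,
\begin{alignat*}{2}
 \liminf_{N\to\infty}\,\gap_N&\ge c&\qquad&\text{if }\beta<\beta_*\,,\\
 \limsup_{N\to\infty}\,\tfrac1N\log\gap_N&\le-c&&\text{if }\beta>\beta_*\,.
\end{alignat*}
\end{theo}

\begin{rem}\label{r:main}
(1) For $\xi(q)=q^p$ we have $d\equiv p-1$ and
\[
 \beta_*^2=\frac{p^{p-1}\,w_*(p-1)}{4(p-1)(p-2)^{p-2}}\,.
\]
Here $\Sigma(p-1,w)$ is the complexity from \cite{ABC} at the energy
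$\sqrt{K(p-1,w)}$, and $\beta_*$ is the number $1/T_{BBM}$ of \cite{BJ24}.

(2) Let $\xi(q)=q^2/2+aq^3/6$ with $0<a\le2$, so that \eqref{e:SL} holds exactly for
$\beta<1$. If $a\le4/3$, then $w_*(d)>1/d$ and $d(q)\le1+aq/2$ give $\beta_*=1$. On
the other hand \eqref{e:Sigma2} yields $w_*(d)=1-\frac12(d-1)+o(d-1)$ as $d\to1$, and
an expansion at $q=0$ shows $\beta_*<1$ if $a>8/5$.

(3) We make no claim for $\beta=\beta_*$ or for models with an external field.
\end{rem}

\subsection{High temperature}

The lower bound comes from a deterministic criterion. We consider smooth functions
$h=h_N$ on $\R^N$, one for each $N$, and define $\mu$, $\gap_N$, $F$, $y$, $D$ as
before. We assume:
\begin{itemize}
\item[(H1)] For each $j\ge0$ there is $C_j$ with $\|\nabla^jh\|\le C_j$ on
$\{|m|\le2\}$ for all large $N$.
\item[(H2)] For each $\eta>0$ there is $n(\eta)$ such that, for all large $N$ and all
$|m|\le1$, at most $n(\eta)$ eigenvalues of $\nabla^2h(m)$ exceed
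$2\sqrt{\xi''(|m|^2)}+\eta$.
\item[(H3)] The Wasserstein-$1$ distance between the empirical eigenvalue
distribution of $\nabla^2h(m)$ and $\mathsf{s}_{|m|^2}$ tends to zero uniformly in
$|m|\le1$.
\item[(H4)] We have $\nabla h(0)=0$, and there are $r_0,\gamma,\eta_0\in(0,1)$ such
that, for all large $N$,
\[
 \Lambda(m)\ge\gamma\quad\text{if }|m|\le r_0\,,\qquad
 |y(m)|\ge\eta_0\quad\text{if }r_0\le|m|<1\,.
\]
\end{itemize}

\begin{theo}[Criterion for a spectral gap]\label{t:crit}
Let $W<1$ on $[0,1]$ and let \textup{(H1)--(H4)} hold. Then
$\liminf_N\gap_N\ge c$, where $c>0$ depends only on $\xi$ and on the constants in the
hypotheses.
\end{theo}

\begin{prop}[Absence of nontrivial TAP solutions]\label{p:H4}
Let $W(0)<1$ and $W(q)<w_*(d(q))$ for all $q\in(0,1)$. Then the Gaussian polynomials
$h$ almost surely satisfy \textup{(H1)--(H4)} with deterministic constants.
\end{prop}

\subsection{Low temperature}

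\begin{theo}[Existence of a bottleneck]\label{t:slow}
Suppose that there is $q\in(0,1)$ with $W(q)>w_*(d(q))$. Then there is $c>0$ such that
$\limsup_N\frac1N\log\gap_N\le-c$ almost surely.
\end{theo}

These three statements imply Theorem~\ref{t:main}. Indeed, replacing $\xi$ by
$\beta^2\xi$ leaves $d$ unchanged and multiplies $W$ by $\beta^2$. For $\beta<\beta_*$
we get $W\le(\beta/\beta_*)^2\,w_*(d)$ on $(0,1)$ and hence $W<1$ on $[0,1]$. For
$\beta>\beta_*$ we get the hypothesis of Theorem~\ref{t:slow}.

\section{Preparation of the proofs}\label{s:prep}

\subsection{Tools from Gaussian analysis}

Differentiation of the covariance gives
\begin{equation}\label{e:cov}
 N\,\E\,\partial_uh(m)\,\partial_vh(m')
 =\xi'(\la m,m'\ra)\la u,v\ra+\xi''(\la m,m'\ra)\la u,m'\ra\la v,m\ra\,.
\end{equation}
In the same way the compression of $\nabla^2h(m)$ to $m^\perp$ is $\sqrt{\xi''(q)}$
times a GOE matrix and is independent of $\nabla h(m)$. Uniform control of the
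Hessian by a net argument, as in the next lemma, goes back to Subag \cite{Su21}.

\begin{lem}\label{l:H123}
The Gaussian polynomials $h$ almost surely satisfy \textup{(H1)--(H3)} with
deterministic constants.
\end{lem}

\begin{proof}
By a net argument, a standard Gaussian tensor of fixed order has operator norm at
most $C\sqrt N$ with probability at least $1-e^{-N}$. This gives (H1).

Let $G$ be a GOE matrix. The sum of its $n$ largest eigenvalues has mean at most $2n$
and is $\sqrt n$-Lipschitz for $\|\cdot\|_{HS}$. By Gaussian concentration the $n$-th
largest eigenvalue exceeds $2+\eta$ with probability at most $e^{-Nn\eta^2/4}$. The
Wasserstein distance of the eigenvalue distribution from the semicircle law is
$CN^{-1/2}$-Lipschitz and has mean $o(1)$. So it exceeds $\eta$ with probability at
most $e^{-c\eta^2N^2}$ for large $N$ (cf.~\cite{AGZ}). We apply this to the compressed
Hessians at the at most $(3/\rho)^N$ points of a $\rho$-net of the unit ball. For
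fixed $\eta,\rho$ and large $n$ the failure probabilities are summable. Interlacing
passes from the compression to the full Hessian, and Weyl's inequality with (H1)
passes from the net to the ball. As $\eta$ and $\rho$ are arbitrary, (H2) and (H3)
follow.
\end{proof}

\begin{lem}\label{l:first}
Let $|m|^2=q$ and $\zeta=\zeta(q,w)$. For fixed $\eta\in(0,1]$ and uniformly for
$(q,w)$ in compact subsets of $(0,1)^2$,
\[
 \operatorname{area}(\sqrt q\,\Sp)\;\Prob\big(|\nabla h(m)-\zeta m|\le\eta\big)
 =\omega_N\eta^N\exp N\big(\Sigma(d(q),w)-J(q,w)+O(\eta)+o(1)\big)\,.
\]
\end{lem}

\begin{proof}
The area is $(2\pi eq/N)^{N/2}e^{o(N)}$. By \eqref{e:cov} the density of $\nabla h(m)$
on the $\eta$-ball around $\zeta m$ is
\[
 \Big(\frac{N}{2\pi\xi'(q)}\Big)^{N/2}
 \exp N\Big(-\frac{q\zeta^2}{2(\xi'(q)+q\xi''(q))}+O(\eta)+o(1)\Big)\,.
\]
Since $q\zeta^2/(\xi'(q)+q\xi''(q))=K(d(q),w)$, the claim follows from
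\eqref{e:Sigma} and \eqref{e:sc}.
\end{proof}

We also need the following criterion for replica symmetry. It is a consequence of the
Crisanti--Sommers formula, see Talagrand \cite[Sect.~2]{Ta} and, for mixtures with odd
terms, Chen \cite{Ch}.

\begin{prop}\label{p:RS}
Let $\hat\xi$ be a polynomial with nonnegative coefficients and without constant and
linear term, and let $\hat\xi(s)+\log(1-s)+s\le0$ on $[0,1)$. Let $\hat h$ be centered
Gaussian with covariance $\hat\xi(\la x,x'\ra)/N$. Then
$\frac1N\log\int_\Sp e^{N\hat h}\to\hat\xi(1)/2$ in probability, where $\Sp$ carries
the uniform probability measure.
\end{prop}

\subsection{Dimension-free calculus}

We call a sequence of smooth maps, indexed by $N$, \emph{tame} if their derivatives of
each order $j\ge1$ are bounded in operator norm independently of $N$. Matrix values
are also measured in operator norm. Tame maps whose first derivatives have uniformly
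bounded inverses are called \emph{regular}. The usual Banach space proofs involve no
dimension and give the following rules.
\begin{itemize}
\item[(T1)] Tameness is preserved by composition, by products of bounded maps, and by
inversion of uniformly invertible matrices. The inverse and the implicit function
theorem produce tame maps on balls whose radius does not depend on $N$. The flow of a
bounded tame vector field over a bounded time is regular.
\item[(T2)] If $A$ is a bounded, tame, uniformly invertible $N\times N$ matrix field,
then $\frac1N\log|\det A|$ is tame. This holds since $\frac1N|\tr B|\le\|B\|$.
\item[(T3)] If tame functions tend to zero uniformly on balls of fixed radius, then so
do their gradients and Hessians at the centers. This follows from Taylor's formula.
\end{itemize}

\begin{lem}\label{l:bochner}
Let $y:\Omega\to\R^N$ be a local diffeomorphism on a manifold $\Omega$, used as
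coordinates, and let $L$ be smooth on $\Omega$. Then every compactly supported
Lipschitz field $Z:\Omega\to\R^N$ satisfies
\[
 \int_\Omega\la\nabla^2L\,Z,Z\ra\,e^L\dd y\le\int_\Omega\|\nabla Z\|_{HS}^2\,e^L\dd y\,.
\]
\end{lem}

\begin{proof}
We may assume that $Z$ is smooth. Two integrations by parts give Bochner's identity
\[
 \int\big(\Div Z+\la\nabla L,Z\ra\big)^2e^L\dd y
 =\int\big(\tr((\nabla Z)^2)-\la\nabla^2L\,Z,Z\ra\big)e^L\dd y\,.
\]
The left side is nonnegative and $\tr((\nabla Z)^2)\le\|\nabla Z\|_{HS}^2$.
\end{proof}

\subsection{An inequality for generating functions}

For $d>1$ we set $K_*(d):=2d\log d/(d-1)$. For $\nu(r)=r^{p-1}$ the next lemma is the
inequality behind Subag's second moment estimate \cite{Su17a}.

\begin{lem}\label{l:gen}
Let $\nu$ be a polynomial with nonnegative coefficients such that $\nu(0)=0$,
$\nu(1)=1$, and $d:=\nu'(1)>1$. For $0<r<1$ set
\begin{equation}\label{e:kDelta}
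 \Pi:=\frac{1-\nu(r)^2}{1-r^2}\,,\qquad k:=\frac{r-\nu(r)}{1-r^2}\,,\qquad
 \Delta:=kr-\frac{k^2}{1+kr+\nu'(r)}\,.
\end{equation}
Then
\[
 0\le\frac{2K_*(d)\,\Delta}{1+d+\Delta}\le\log\Pi\,.
\]
\end{lem}

\begin{proof}
From $k(1-r^2)=r-\nu(r)>0$ we get
\begin{equation}\label{e:Delta2}
 \Delta=\frac{k\,(\nu(r)+r\nu'(r))}{1+kr+\nu'(r)}\ge0\,.
\end{equation}
We first reduce the claim to a power with real exponent. Write $r=e^{-a}$ and
$\nu(r)=e^{-b}$, and put $d_0:=b/a>1$. The function $u\mapsto\log\nu(e^{-u})$ is convex
and vanishes at $0$. Comparing its chord over $[0,a]$ with its slopes at the
endpoints, we obtain
\[
 r\nu'(r)/\nu(r)\le d_0\le d\,.
\]
Let $\Delta_0$ be defined as $\Delta$, but with $d_0\nu(r)/r$ in place of $\nu'(r)$.
Then \eqref{e:kDelta} gives
\[
 \Delta\le\Delta_0\le k\le\frac{(d_0-1)\,a}{2\sinh a}\le\frac{d_0-1}2\,.
\]
For $u>1$ we have
\[
 \log u\ge\frac{2(u-1)}{u+1}\ge\frac{(3u+1)(u-1)}{2u^2+u+1}\,,
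\]
and therefore, for $u\ge d_0$,
\[
 \frac{K_*'(u)}{K_*(u)}=\frac{u-1-\log u}{u(u-1)\log u}\le\frac2{3u+1}
 \le\frac1{1+u+\Delta_0}\,.
\]
So $K_*(u)/(1+u+\Delta_0)$ is nonincreasing on $[d_0,\infty)$. It thus suffices to
prove the claim with $(d_0,\Delta_0)$ in place of $(d,\Delta)$.

Let $S(u):=\sinh(u)/u$ and let $\operatorname{av}$ denote the mean value over $[a,b]$.
By \eqref{e:Delta2},
\[
 \frac{\Delta_0}{1+d_0+\Delta_0}=\frac{k\,\nu(r)}{\Pi+d_0\nu(r)/r}
 =\frac{e^{-a}-e^{-b}}{2b\,(S(a)+S(b))}\,.
\]
Moreover $K_*(d_0)=2b\operatorname{av}(1/u)$ and
$\log\Pi=\int_a^be^{-u}/\sinh(u)\dd u$. Hence we have to show
\[
 \operatorname{av}\Big(\frac{e^{-u}}{u\,S(u)}\Big)\ge
 \operatorname{av}(e^{-u})\,\operatorname{av}\Big(\frac1u\Big)\,\frac{2}{S(a)+S(b)}\,.
\]
The functions $e^{-u}$, $1/u$, and $1/S$ are positive and decreasing. By Chebyshev's
inequality the mean of their product is at least the product of their means. Finally
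$\operatorname{av}(1/S)\ge1/\operatorname{av}(S)\ge2/(S(a)+S(b))$, since $S$ is convex.
\end{proof}

We will combine this lemma with the implication
\begin{equation}\label{e:KK}
 \Sigma(d,w)>0\quad\Longrightarrow\quad K(d,w)<K_*(d)\,.
\end{equation}
It holds because, for $0<w\le1$,
\[
 2\Sigma(d,w)+\frac{d-1}{2d}\big(K(d,w)-K_*(d)\big)=\frac{w-w^{-1}}2-\log w\le0\,.
\]

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:crit}}

Let $N$ be large. By \eqref{e:edge} we may decrease $\gamma$ so that
$z(q)-2\sqrt{\xi''(q)}\ge2\gamma$ for all $q$. The last term of $D(m)$ in \eqref{e:yD}
has rank one. So, by (H2), there is $n_0$ such that
\begin{equation}\label{e:n0}
 \text{$D(m)$ has at most $n_0$ eigenvalues below $\gamma$, for every $|m|<1$.}
\end{equation}
By (H3) and \eqref{e:sc} we have, for any fixed $\delta,\lambda>0$,
\begin{equation}\label{e:trace}
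 \sup\Big\{\big|\tfrac1N\tr D(m)^{-1}-(1-|m|^2)\big|\;;\;
 |m|^2\le1-\delta,\ \Lambda(m)\ge\lambda\Big\}\to0\,.
\end{equation}
We add one Gaussian variable and work on
\[
 \cM:=\Sp\times(-1,1)\qquad\text{with}\qquad
 \hat\mu:=e^{N(h(x)-\varrho^2/2)}\dd x\dd\varrho\,.
\]
Each $\mathbf p=(x,\varrho)\in\cM$ will be the endpoint at $t=\infty$ of a curve
$m_t(\mathbf p)$ along which $y_t:=y(m_t)$ solves
\begin{equation}\label{e:flow}
 \dot y_t=\tfrac12\big(m_t+y_t/t\big)\,.
\end{equation}

\medskip\noindent
\emph{Step 1: The flow near the sphere.}
For $\frac12<|Y|<2$ and small $s$ consider the system
\[
 \big(\alpha^{-1}+s^2\alpha\,\xi''(1-s\alpha)\big)m-s\nabla h(m)=Y\,,\qquad
 |m|^2=1-s\alpha
\]
for $(m,\alpha)$. For $s>0$ it implies $y(m)=Y/s$. For $s=0$ it has the solution
$(Y/|Y|,1/|Y|)$, and there the linearization has a bounded inverse. By (T1) we obtain
solutions
\[
 m=Y/|Y|+s\,M(Y,s)\,,\qquad\alpha=1/|Y|+O(s)
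\]
for $|s|\le s_0$, where $M$ is bounded and tame.

Put $s=\sigma^2$ and $Y=(1+\sigma\varrho_\sigma)\,x_\sigma$, where
$(x_\sigma,\varrho_\sigma)\in\Sp\times\R$ solves
\begin{equation}\label{e:ode}
 \frac{\mathrm{d}\varrho_\sigma}{\mathrm{d}\sigma}=-\la M,x_\sigma\ra\,,\qquad
 \frac{\mathrm{d}x_\sigma}{\mathrm{d}\sigma}
 =-\frac{\sigma\,(M-\la M,x_\sigma\ra x_\sigma)}{1+\sigma\varrho_\sigma}\,,\qquad
 (x_0,\varrho_0)=\mathbf p\,,
\end{equation}
with $M=M(Y,\sigma^2)$. For a small constant $\sigma_0$ the solution exists on
$[0,\sigma_0]$ for all $\mathbf p\in\cM$, and
\[
 \frac{\mathrm{d}Y}{\mathrm{d}\sigma}=\varrho_\sigma x_\sigma-\sigma M=\frac{Y-m}\sigma\,.
\]
With $t=\sigma^{-2}$, $m_t=m$, and $y_t=tY$ this is \eqref{e:flow} for
$t\ge T:=\sigma_0^{-2}$. As $z(q)\to\infty$ and $z'(q)>0$ for $q$ near $1$, we can take
$\sigma_0$ so small that $\Lambda(m_t)\ge1$ for $t\ge T$. The maps
$\mathbf p\mapsto y_T$ and $\mathbf p\mapsto m_T$ are injective and regular, and
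$|y_T|\le2T$.

\medskip\noindent
\emph{Step 2: The flow in the interior.}
As long as $\Lambda(m_t)>0$, equation \eqref{e:flow} is the differential equation
\begin{equation}\label{e:flowm}
 \dot m=\tfrac12D(m)^{-1}\big(m+y(m)/t\big)\,.
\end{equation}
It implies $\frac{\mathrm{d}}{\mathrm{d}t}(y_t/\sqrt t)=m_t/(2\sqrt t)$. So every backward
continuation satisfies
\begin{equation}\label{e:ybound}
 |y_t|\le3\sqrt{Tt}\qquad\text{for }t\le T\,.
\end{equation}
We now fix three constants, in this order. First, $\delta>0$ is such that
$|y(m)|\le3T$ implies $|m|^2<1-2\delta$. Let $C_F$ bound $\|\nabla^3F\|$ on
$\{|m|^2\le1-\delta\}$. Second, $\eps\in(0,T)$ is such that
\begin{equation}\label{e:eps}
 3\sqrt{T\eps}<\tfrac12\min\{\eta_0,\gamma r_0\}\,,\qquad \eps^{-1}\ge\gamma^{-1}+2\,.
\end{equation}
Third, $\lambda>0$ is such that
\begin{equation}\label{e:lambda}
 8\lambda\le\gamma\,,\qquad (4\lambda)^{-1}\ge\eps^{-1}+32\,C_F^2\gamma^{-4}+2\,.
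\end{equation}

We multiply the right side of \eqref{e:flowm} by a Lipschitz cutoff that equals $1$
where $\Lambda\ge\lambda$ and $|m|^2\le1-2\delta$, and that vanishes where
$\Lambda\le\lambda/2$ or $|m|^2\ge1-\delta$. The modified equation defines
$m_t(\mathbf p)$ for all $\mathbf p\in\cM$ and $t\in[\eps,T]$. This map is injective in
$\mathbf p$, and $\Lambda(m_t(\mathbf p))$ is Lipschitz in $(t,\mathbf p)$ uniformly in
$N$. For $t\in[\eps,T]$ set
\begin{align*}
 \Omega_t&:=\{\mathbf p\in\cM\;;\;\Lambda(m_{t'}(\mathbf p))>\lambda
 \text{ for all }t'\in[t,T]\}\,,\\
 \mathcal K_t&:=\{\mathbf p\in\cM\;;\;|\varrho|\le\tfrac12,\
 \Lambda(m_{t'}(\mathbf p))\ge\tfrac32\lambda\text{ for all }t'\in[t,T]\}\,,
\end{align*}
and put $\Omega_t:=\cM$ for $t>T$. By \eqref{e:ybound} the cutoff is inactive on
$[t,T]$ for $\mathbf p\in\Omega_t$. Hence $\mathbf p\mapsto y_t$ is regular on the open
set $\Omega_t$, and we use it as coordinates. The set $\Omega_t$ contains a ball of
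fixed radius around each point of the compact set $\mathcal K_t$.

\medskip\noindent
\emph{Step 3: The transported density.}
On $\Omega_t$ we have $\hat\mu=e^{N\ell_t}\dd y_t$ with
\[
 \ell_t(\mathbf p):=h(x)-\tfrac12\varrho^2-\tfrac1N\log|\det\nabla_{\mathbf p}y_t|\,.
\]
We compare $\ell_t$ with
\[
 U_t(m):=F(m)+\la y(m),m\ra-\frac{|y(m)|^2}{2t}-\frac{t-1+\log t}2\,.
\]
In the coordinates $y$ we have
\begin{equation}\label{e:HessU}
 \nabla_yU_t=m-y/t\,,\qquad\nabla_y^2U_t=D^{-1}-I/t\,.
\end{equation}
Let $e_t:=\ell_t-U_t(m_t)$. We claim that, for each $t\in[\eps,T]$,
\begin{equation}\label{e:error}
 \sup_{\Omega_t}|e_t|+\sup_{\mathcal K_t}\big(|\nabla_ye_t|+\|\nabla_y^2e_t\|\big)\to0\,.
\end{equation}

Liouville's formula and \eqref{e:HessU} give, along \eqref{e:flow},
\[
 \frac{\mathrm{d}}{\mathrm{d}t}\ell_t=-\frac{\tr D(m_t)^{-1}}{2N}-\frac1{2t}\,,\qquad
 \frac{\mathrm{d}}{\mathrm{d}t}U_t(m_t)=-\frac{1-|m_t|^2}2-\frac1{2t}\,.
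\]
So \eqref{e:trace} shows that $e_t-e_{t'}\to0$ uniformly on $\Omega_t$ for every fixed
$t'=\sigma^{-2}\ge T$. The flow \eqref{e:ode} has Jacobian $e^{O(\sigma)N}$, and
$(x_\sigma,\varrho_\sigma)\mapsto y_{t'}$ has Jacobian
$t'^N\sigma(1+\sigma\varrho_\sigma)^{N-1}$. Thus
\[
 \ell_{t'}=h(x)-\tfrac12\varrho^2-\log t'+O(\sigma)+o(1)\,.
\]
On the other hand $1-|m|^2=\alpha/t'$ for $m=m_{t'}$, and therefore
\[
 U_{t'}(m)=h(m)-\frac{t'}2|Y-m|^2+\frac{\log\alpha-\alpha+1}2-\log t'+O(\sigma)\,.
\]
Here $\alpha=1+O(\sigma)$, $m=x+O(\sigma)$, and $\sqrt{t'}\,(Y-m)=\varrho x+O(\sigma)$.
Hence $e_{t'}=O(\sigma)+o(1)$. Since $\sigma$ is arbitrary, $\sup_{\Omega_t}|e_t|\to0$.
By (T1) and (T2), $e_t$ is a tame function of $y$ on a ball of fixed radius around
each point of $\mathcal K_t$. Now (T3) gives \eqref{e:error}.

\medskip\noindent
\emph{Step 4: Regions where $D$ has a small eigenvalue.}
Fix $t\in[\eps,T]$ and let $g$ be Lipschitz on $\cM$ with support in
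$\mathcal K_t\cap\{\Lambda(m_t)\le3\lambda\}$. We claim that
\begin{equation}\label{e:local}
 N\int g^2\dd\hat\mu\le C\int|\nabla g|^2\dd\hat\mu\,.
\end{equation}
Let $\psi:\R\to[0,1]$ be smooth with $\psi=1$ on $(-\infty,3\lambda]$ and $\psi=0$ on
$[4\lambda,\infty)$, and put $A:=\psi(D(m_t))$. On the support of $g$ we have
$1\le\tr A^2\le n_0$. We apply Lemma~\ref{l:bochner} on $\Omega_t$ with $L=N\ell_t$ to
each column of $gA$ and add the results. This gives
\begin{equation}\label{e:boch}
 N\int g^2\tr(A\,\nabla_y^2\ell_t\,A)\dd\hat\mu\le
 2n_0\int|\nabla_yg|^2\dd\hat\mu+2\int g^2\sum_l\|\partial_{y_l}A\|_{HS}^2\dd\hat\mu\,.
\end{equation}
By \eqref{e:HessU} and \eqref{e:error},
\begin{equation}\label{e:gain}
 \tr(A\,\nabla_y^2\ell_t\,A)\ge\big((4\lambda)^{-1}-\eps^{-1}-o(1)\big)\tr A^2 .
\end{equation}

We evaluate the sum in \eqref{e:boch} in an orthonormal eigenbasis of $D$, with
eigenvalues $\lambda_i>\lambda$. Let $F_{ijl}$ be the entries of $\nabla^3F$ and let
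$\psi[\lambda_i,\lambda_j]$ be the divided differences of $\psi$. Since
$\partial m/\partial y=D^{-1}$, the formula for the derivative of a matrix function
gives
\[
 \sum_l\|\partial_{y_l}A\|_{HS}^2
 =\sum_{i,j,l}\psi[\lambda_i,\lambda_j]^2\,F_{ijl}^2\,\lambda_l^{-2}\,.
\]
The sum of $F_{ijl}^2$ over any one index is at most $C_F^2$. Terms with
$\lambda_i,\lambda_j\ge\gamma$ vanish. By \eqref{e:n0}, those with
$\lambda_i,\lambda_j<\gamma$ contribute at most
$n_0^2\|\psi'\|_\infty^2C_F^2\lambda^{-2}\le C$. If $\lambda_i<\gamma\le\lambda_j$, then
$|\psi[\lambda_i,\lambda_j]|\le2\psi(\lambda_i)/\gamma$, because $4\lambda\le\gamma/2$.
The same holds with $i$ and $j$ exchanged. As
$\sum_l\lambda_l^{-2}\le N\gamma^{-2}+n_0\lambda^{-2}\le2N\gamma^{-2}$, we obtain
\begin{equation}\label{e:loss}
 \sum_l\|\partial_{y_l}A\|_{HS}^2\le16\,C_F^2\gamma^{-4}N\tr A^2+C\,.
\end{equation}
The point is that the coefficient of $N$ does not depend on $\lambda$. Inserting
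\eqref{e:gain} and \eqref{e:loss} in \eqref{e:boch} and using \eqref{e:lambda}, we get
$N\int g^2\dd\hat\mu\le2n_0\int|\nabla_yg|^2\dd\hat\mu$. This implies \eqref{e:local},
since $y_t$ is regular.

\medskip\noindent
\emph{Step 5: The region where the flow reaches time $\eps$.}
We claim that \eqref{e:local} also holds if $g$ is supported in $\mathcal K_\eps$ and
$\int g\dd\hat\mu=0$.

By \eqref{e:ybound}, \eqref{e:eps}, and (H4) we have $|y_\eps|<\gamma r_0/2$ and
$|m_\eps|<r_0$ on $\Omega_\eps$. On $\{|m|\le r_0\}$ the function $-F$ is
$\gamma$-strongly convex with minimum at $0$. So $y$ is injective there and its image
contains the ball $B:=\{|y|<\gamma r_0\}$. Thus $y_\eps$ identifies $\Omega_\eps$ with
an open subset of $B$, and $U_\eps$ is a function of $y$ on all of $B$. By
\eqref{e:HessU} and \eqref{e:eps} its Hessian is at most $-2I$. Define
\[
 \tilde e(y):=\inf_{y'\in\mathcal K_\eps}
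 \Big(e_\eps(y')+\la\nabla e_\eps(y'),y-y'\ra+\tfrac12|y-y'|^2\Big)\qquad(y\in B)\,.
\]
For $y,y'\in\mathcal K_\eps$ the bracket is at least $e_\eps(y)$. If $|y-y'|$ is below a
small constant, this follows from Taylor's formula, tameness, and \eqref{e:error}.
Otherwise it follows from \eqref{e:error} alone. So $\tilde e=e_\eps$ on
$\mathcal K_\eps$, and $\tilde e-\frac12|y|^2$ is concave. Consequently the measure
$e^{N(U_\eps+\tilde e)}\dd y$ on $B$ is $N$-strongly log-concave and coincides with
$\hat\mu$ on $\mathcal K_\eps$. The Brascamp--Lieb inequality \cite{BL} gives
$N\int g^2\dd\hat\mu\le\int|\nabla_yg|^2\dd\hat\mu$, and the claim follows.

\medskip\noindent
\emph{Step 6: Conclusion.}
Choose times $T=t_0>t_1>\dots>t_n=\eps$, independent of $N$, such that
$t\mapsto\Lambda(m_t(\mathbf p))$ oscillates by at most $\lambda/2$ on each interval.
Let $\theta:\R\to[0,\pi/2]$ be Lipschitz with $\theta=\pi/2$ on $(-\infty,2\lambda]$ and
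$\theta=0$ on $[3\lambda,\infty)$. With $\theta_j:=\theta(\Lambda(m_{t_j}))$ put
\[
 \chi_j:=\sin\theta_j\prod_{1\le i<j}\cos\theta_i\quad(1\le j\le n)\,,\qquad
 \chi_0:=\prod_{1\le i\le n}\cos\theta_i\,.
\]
Then $\sum_{j=0}^n\chi_j^2=1$ and $|\nabla\chi_j|\le C$. Let $f$ be Lipschitz with
support in $\{|\varrho|\le\frac12\}$ and suppose that
\begin{equation}\label{e:orth}
 \int f\chi_0\dd\hat\mu=0\,.
\end{equation}
Step~5 applies to $f\chi_0$, and Step~4 with $t=t_j$ applies to $f\chi_j$ for $j\ge1$.
Summation gives
\[
 N\int f^2\dd\hat\mu\le C\sum_j\int|\nabla(f\chi_j)|^2\dd\hat\mu
 \le C\int\big(|\nabla f|^2+f^2\big)\dd\hat\mu\,.
\]
Let $\varphi$ be an eigenfunction that attains \eqref{e:gap}. Let $\vartheta$ be a
fixed cutoff with support in $[-\frac12,\frac12]$ that equals $1$ near $0$. Some
nonzero function $f=(a+b\varphi(x))\,\vartheta(\varrho)$ satisfies \eqref{e:orth}, and
for it $\int|\nabla f|^2\dd\hat\mu\le(N\gap_N+C)\int f^2\dd\hat\mu$. Hence
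$N\le C(N\gap_N+C)$, which proves the theorem. \qed

\subsection{Proof of Proposition~\ref{p:H4}}

By Lemma~\ref{l:H123} only (H4) is left. Clearly $\nabla h(0)=0$, and $\nabla^2h(0)$ is
$\sqrt{\xi''(0)}$ times a GOE matrix. So $\Lambda(0)$ is eventually bounded below by a
positive constant, by \eqref{e:edge}. Now (H1) provides $r_0$ and $\gamma$. By (H1)
there is also a small $\delta>0$ with $|y(m)|\ge1$ for $|m|^2\ge1-\delta$. It remains
to treat $r_0^2\le|m|^2\le1-\delta$.

Write $J(q):=J(q,W(q))$ and $\mathcal I:=[r_0^2/2,1-\delta/2]$. By hypothesis there is
$\theta\in(0,1)$ with $\Sigma(d(q),W(q))\le-5\theta$ on $\mathcal I$. For a small
$\eta>0$ consider
\[
 V:=\int_{\{|m|^2\in\mathcal I,\ |y(m)|\le(1+\theta)\eta\}}e^{NJ(|m|^2)}\dd m\,.
\]
Lemma~\ref{l:first} gives $\E V\le\omega_N\eta^Ne^{-3\theta N}$ for large $N$. So,
almost surely, for all large $N$
\begin{equation}\label{e:V}
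 V<\omega_N\eta^Ne^{-2\theta N}.
\end{equation}

Suppose that $|y(m_0)|\le\eta^2$ with $q_0=|m_0|^2\in[r_0^2,1-\delta]$. Let
$B:=|D(m_0)|+\theta I$ and consider the ellipsoid of all $m_0+u$ with $|Bu|\le\eta$.
There $|u|\le\eta/\theta$, and so
\[
 |y(m_0+u)|\le\eta^2+\eta+C\eta^2/\theta^2\le(1+\theta)\eta\,,\qquad
 J(|m_0+u|^2)\ge J(q_0)-\theta/2\,,
\]
and $|m_0+u|^2\in\mathcal I$, provided $\eta$ is small. By (H3) and \eqref{e:sc},
uniformly in $m_0$,
\[
 \tfrac1N\log\det B=\int\log(z(q_0)+\theta-u)\,\mathsf{s}_{q_0}(\mathrm{d}u)+o(1)
 \le J(q_0)+\theta+o(1)\,.
\]
The ellipsoid has volume $\omega_N\eta^N/\det B$, so its contribution to $V$
contradicts \eqref{e:V}. Thus (H4) holds with $\eta_0=\eta^2$. \qed

\subsection{Proof of Theorem~\ref{t:slow}}

\emph{Step 1: Choice of parameters.}
We may assume that
\begin{equation}\label{e:q}
 W(q)>w_*(d(q))\qquad\text{and}\qquad W<1\text{ on }[q,1]\,.
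\end{equation}
Indeed, if the second condition fails, there is a largest $q_1<1$ with $W(q_1)=1$.
Since $w_*(d(q_1))<1$, any slightly larger number satisfies \eqref{e:q}. We fix $w$
with $w_*(d(q))<w<W(q)$ and write $d,\zeta,J,K,\Sigma$ for the values at $(q,w)$. By
\eqref{e:KK},
\begin{equation}\label{e:param}
 \Sigma>0\,,\qquad K<K_*(d)\,,\qquad\zeta>z(q)>2\sqrt{\xi''(q)}\,.
\end{equation}
Below $\eta>0$ is a small parameter, and constants do not depend on it. We write
$o_\eta(1)$ for a quantity that tends to zero if first $N\to\infty$ and then
$\eta\to0$.

\medskip\noindent
\emph{Step 2: Good centers.}
For $|m|^2=q$ and $0<a<q^{-1/2}$ set
\[
 \Phi_m(a):=\tfrac12\log(1-a^2q)+\tfrac1N\log\int e^{Nh(am+v)}\dd v\,,
\]
where $\mathrm{d}v$ is the uniform probability measure on the sphere of radius
$\sqrt{1-a^2q}$ in $m^\perp$. Under $\mu$, the variable $\la x,m\ra/q$ has a density
proportional to $(1-a^2q)^{-3/2}e^{N\Phi_m(a)}$. With constants $C_0,\tau,\kappa>0$
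specified below, we call $m\in\sqrt q\,\Sp$ \emph{good} if
\begin{itemize}
\item[(G1)] $|\nabla h(m)-\zeta m|\le\eta$,
\item[(G2)] $\|\nabla^jh\|\le C_0$ on the unit ball for $j\le3$,
\item[(G3)] the compression of $\zeta I-\nabla^2h(m)$ to $m^\perp$ has determinant at
least $e^{N(J-\eta)}$,
\item[(G4)] $\Phi_m(1+\tau)\ge\Phi_m(1)+\kappa$.
\end{itemize}
Fix $m$ and condition on $\nabla h(m)=g$, where $|g-\zeta m|\le\eta$. We claim that
(G2)--(G4) then hold with probability $1-o(1)$, uniformly in $g$.

The conditioned field has the law of $x\mapsto h(x)+\la b(x),g-\nabla h(m)\ra$ with
\[
 b(x)=\xi'(\la x,m\ra)\,\big(\xi'(q)I+\xi''(q)mm^T\big)^{-1}x\,.
\]
So (G2) follows from Lemma~\ref{l:H123} for a suitable $C_0$. The compressed Hessian
is not affected by the conditioning. As $\zeta$ lies beyond the edge, (G3) follows
from \eqref{e:sc}.

By (G1) and (G2) we have, for small $\tau>0$,
\[
 F((1+\tau)m)-F(m)\ge\tau q\,(\zeta-z(q))-C\tau^2-\eta\,.
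\]
We fix $\tau$ so small that $(1+2\tau)^2q<1$ and
$2\kappa:=\tau q(\zeta-z(q))-C\tau^2>0$. For $a\in\{1,1+\tau\}$ and $v\perp m$ write
\[
 h(am+v)=h(am)+\la\nabla h(am),v\ra+\tilde h_a(v)\,.
\]
The field $\tilde h_a$ consists of the terms of degree at least two in $v$. Its law is
rotation invariant, and it is independent of $(\nabla h(m),h(am),\nabla h(am))$. Put
$q'=a^2q$. Rescaled to the unit sphere, $\tilde h_a$ has the mixture
\[
 \hat\xi(s)=\xi(q'+(1-q')s)-\xi(q')-(1-q')\,\xi'(q')\,s\,.
\]
By \eqref{e:q} we have $\hat\xi''(s)\le(1-s)^{-2}$. Integrating twice, we see that
Proposition~\ref{p:RS} applies; the change of dimension from $N$ to $N-1$ does not
affect the limit. Thus, without the term linear in $v$, we would have
$\Phi_m(a)=F(am)+o(1)$ in probability.

For $a=1$ the linear term is at most $\eta$, so $\Phi_m(1)\le F(m)+\eta+o(1)$. For
$a=1+\tau$, Jensen's inequality gives
$\Phi_m(a)\ge F(am)+\la\nabla h(am),\bar v\ra-o(1)$, where $\bar v$ is the barycenter of
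the Gibbs measure of $\tilde h_a$. This vector is bounded, rotation invariant in
$m^\perp$, and independent of $\nabla h(am)$. So the scalar product tends to zero in
probability. If $3\eta\le\kappa$, we obtain (G4) and the claim.

Let $I$ be the area of the set of good points. With Lemma~\ref{l:first} we conclude
\begin{equation}\label{e:EI}
 \E I=\omega_N\eta^N\,e^{N(\Sigma-J+o_\eta(1))}.
\end{equation}

\medskip\noindent
\emph{Step 3: Pairs of good centers.}
For $m,m'\in\sqrt q\,\Sp$ put $r:=\la m,m'\ra/q$. Let $I_2(r_1)$ be the product measure
of the set of pairs of good points with $r\ge r_1$. We use the notation
\eqref{e:kDelta} with $\nu(r):=\xi'(qr)/\xi'(q)$, for which $\nu'(1)=d$, and set
\[
 \Gamma(r):=-\frac12\log\Pi+\frac{K\Delta}{1+d+\Delta}\,.
\]
This function is also defined and continuous near $r=0$, with $\Gamma(0)=0$. We claim
that, for $-\eta\le r_1<1$,
\begin{equation}\label{e:second}
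 \E I_2(r_1)\le(\E I)^2\,e^{No_\eta(1)}
 \Big(e^{-N\Sigma}+\sup_{r_1\le r<1}e^{N\Gamma(r)}\Big)\,.
\end{equation}

First consider good points with $|m-m'|\le\eta^{3/4}$. Let $v$ be the projection of
$m'$ to $m^\perp$, so that $m'=m+v+O(\eta^{3/2})$. By (G1) and (G2), the matrix in (G3)
maps $v$ into a ball of radius $\eta+C\eta^{3/2}$ whose center depends only on $m$. By
(G3), these $m'$ fill an area of at most $\omega_N\eta^Ne^{N(-J+o_\eta(1))}$. In view
of \eqref{e:EI} this gives the first term in \eqref{e:second}.

Now let $|m-m'|>\eta^{3/4}$ and $r\ge-\eta$. Here we use only (G1). Write
$m=ae_++be_-$ and $m'=ae_+-be_-$ with orthonormal $e_\pm$, where $a^2=q(1+r)/2$ and
$b^2=q(1-r)/2$. By \eqref{e:cov}, the components of $\nabla h(m)$ and $\nabla h(m')$
orthogonal to $e_\pm$ form $N-2$ independent pairs with variances $\xi'(q)/N$ and
correlation $\nu(r)$. They are independent of the remaining components. The
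probability that both of these vectors have norm at most $\eta$ is bounded by
\begin{equation}\label{e:trans}
 (\omega_N\eta^N)^2\Big(\frac{N}{2\pi\xi'(q)}\Big)^{N}\big(1-\nu(r)^2\big)^{-N/2}e^{o(N)}.
\end{equation}
For the remaining components consider
\[
 X_+:=\frac{\la\nabla h(m)+\nabla h(m'),e_+\ra}{\sqrt2\,a}\,,\qquad
 X_-:=\frac{\la\nabla h(m)-\nabla h(m'),e_-\ra}{\sqrt2\,b}\,.
\]
If both points satisfy (G1), then $X_\pm=\sqrt2\,\zeta+O(\eta^{1/4})$. By \eqref{e:cov}
the covariance matrix of $(X_+,X_-)$ is
\[
 \frac{\xi'(q)}{qN}
 \begin{pmatrix}
 2\frac{1+\nu(r)}{1+r}+d+\nu'(r)&d-\nu'(r)\\[1mm]
 d-\nu'(r)&2\frac{1-\nu(r)}{1-r}+d+\nu'(r)
 \end{pmatrix}.
\]
Hence $X:=\frac{1+s}2X_++\frac{1-s}2X_-$ has variance
\[
 \frac{\xi'(q)}{qN}\Big(d+(1+s^2)(1+kr)-2ks+s^2\nu'(r)\Big)\,.
\]
For the bounded choice $s=k/(1+kr+\nu'(r))$ the bracket equals $1+d+\Delta$. Since
$q\zeta^2/\xi'(q)=K(1+d)$, the probability of $X\ge\sqrt2\,\zeta-C\eta^{1/4}$ is at most
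\begin{equation}\label{e:plane}
 \exp N\Big(-\frac{K(1+d)}{1+d+\Delta}+o_\eta(1)\Big)\,.
\end{equation}
Under the product measure on pairs, $r$ has the density
$(2\pi eq/N)^N(1-r^2)^{N/2}e^{o(N)}$. The product of this density with \eqref{e:trans}
and \eqref{e:plane} equals $(\E I)^2e^{N(\Gamma(r)+o_\eta(1))}$, because
$2(\Sigma-J)=1+\log(q/\xi'(q))-K$. This proves \eqref{e:second}.

By Lemma~\ref{l:gen},
\[
 \Gamma(r)\le-\frac12\Big(1-\frac{K}{K_*(d)}\Big)\log\Pi\qquad(0<r<1)\,.
\]
Moreover $\Pi>1$ on $(0,1)$ and $\Pi\to d>1$ as $r\to1$. So \eqref{e:param} and
\eqref{e:second} yield a constant $c_1>0$ such that, for small $\eta$ and large $N$,
\begin{equation}\label{e:second2}
 \E I_2(-\eta)\le(\E I)^2e^{No_\eta(1)}\,,\qquad \E I_2(q/8)\le(\E I)^2e^{-c_1N}.
\end{equation}

\medskip\noindent
\emph{Step 4: The bottleneck.}
If $I>0$, let $\bar m$ be the barycenter of the set of good points. The mean of $r$
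over all good pairs is $|\bar m|^2/q\ge0$. As $r\le1$, this forces
$I_2(-\eta)\ge\frac\eta2I^2$. By \eqref{e:second2} and the Paley--Zygmund inequality,
\[
 \Prob\big(I\ge\tfrac12\E I\big)\ge e^{-No_\eta(1)}.
\]
Let $\bar x$ be the barycenter of $\mu$. Suppose that $I\ge\frac12\E I$ and that
$\la\bar x,m\ra\ge q/2$ for all good $m$. Then $|\bar m|\ge q/2$, the mean of $r$ is at
least $q/4$, and so $I_2(q/8)\ge\frac q8I^2\ge\frac q{32}(\E I)^2$. By
\eqref{e:second2} this has probability at most $Ce^{-c_1N}$. Hence, with probability at
least $e^{-No_\eta(1)}$, there is a good $m$ with $\la\bar x,m\ra<q/2$.

For such $m$ put $a(x):=\la x,m\ra/q$. From $\la\bar x,m\ra\ge q-2\mu(a<1)$ we get
$\mu(a<1)\ge q/4$. By (G2) there is a constant $\tau'\in(0,\tau]$ such that $\Phi_m$
oscillates by at most $\kappa/4$ on subintervals of $[1,1+2\tau]$ of length $\tau'$. So
(G4) gives
\[
 \mu(1\le a\le1+\tau')\le e^{-\kappa N/2}\,\mu(a\ge1+\tau)\,.
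\]
The function $f:=\min\{1,(a-1)_+/\tau'\}$ satisfies
$\Var_\mu f\ge\frac q4\,\mu(a\ge1+\tau)$. Its gradient is bounded and supported in
$\{1\le a\le1+\tau'\}$. With $Z_N:=\frac1N\log\gap_N$ we have thus shown
\begin{equation}\label{e:small}
 \Prob(Z_N\le-\kappa/2)\ge e^{-No_\eta(1)}.
\end{equation}

Finally we amplify this probability by concentration, as in Frieze \cite{Fr}. If $h$
changes by at most $u$ uniformly on $\Sp$, then $Z_N$ changes by at most $2u$. So $Z_N$
is a Lipschitz function of the Gaussian coefficients with constant
$2\sqrt{\xi(1)/N}$, and
\begin{equation}\label{e:conc}
 \Prob\big(|Z_N-\E Z_N|\ge u\big)\le2e^{-Nu^2/(8\xi(1))}.
\end{equation}
Since $\kappa$ does not depend on $\eta$, we can choose $\eta$ so small that
\eqref{e:small} and \eqref{e:conc} force $\E Z_N\le-\kappa/4$ for all large $N$.
Another application of \eqref{e:conc} gives $\limsup_NZ_N\le-\kappa/4$ almost surely.
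\qed

\end{document}
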